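\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{dfc}[thm]{Definition-Construction}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Testing Algebraic Independence in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f_1,\dots,f_m$ be polynomials in $n$ variables over a finite field, given by an arithmetic circuit. This article proves that their transcendence degree can be computed in randomized time polynomial in the size of the circuit and in a given bound $t$ on their inseparable degree. The best previous bound in this parameter was polynomial in $\binom{n+t}{n}$. For polynomially bounded $t$, testing algebraic independence is shown to be equivalent to polynomial identity testing, as it is in characteristic zero.
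\end{abstract}

\tableofcontents

\section{Introduction}

In characteristic zero, deciding whether polynomials are algebraically independent is a problem of linear algebra. The reason is the following classical result.\\

\textbf{Theorem.} (Jacobi) If $k$ has characteristic zero and $f_1,\dots,f_m\in k[x_1,\dots,x_n]$ then
$$\trdeg_k k(f_1,\dots,f_m)=\rank\left(\frac{\partial f_l}{\partial x_i}\right).$$

When the $f_l$ are given by an arithmetic circuit, the rank can be found by evaluating at a random point. So algebraic independence can be tested in randomized polynomial time. This criterion underlies the rank extractors of \cite{DGW} and the identity tests of \cite{BMS}.\\

The polynomial $x^p$ shows that the theorem is false in characteristic $p$. Whether an efficient test exists over finite fields is an open problem going back to \cite{DGW} and \cite{Kay}. Here we give such a test whenever the inseparability of the input is polynomially bounded. We first recall what is known.\\

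Jacobi's theorem remains true if $p>d^r$, where $d$ bounds the degrees and $r$ is the transcendence degree \cite{DGW}, \cite{BMS}. For arbitrary $p$, J. Mittmann, N. Saxena and P. Scheiblechner \cite{MSS} used the de Rham--Witt complex to place the problem in $\mathsf{NP}^{\#\mathsf{P}}$. Later Z. Guo, N. Saxena and A. Sinhababu \cite{GSS} placed it in $\mathsf{AM}\cap\mathsf{coAM}$. Neither result gives an efficient algorithm. The algorithmic result closest to ours is stated in terms of the following number.\\

\textbf{Definition.} Let $k$ be a finite field of characteristic $p$, let $K=k(x_1,\dots,x_n)$, and let $L=k(f_1,\dots,f_m)$. The \emph{inseparability} $t(f)$ is the least power $t$ of $p$ such that $L(x_1^t,\dots,x_n^t)$ is a separable extension of $L$.\\

If $K/L$ is algebraic then $t(f)$ is the least power $t$ of $p$ for which every $x_i^t$ is separable over $L$. In the literature on independence testing this is called the inseparable degree of $f$. It divides the inseparable degree $[K:L]_i$ of field theory, which can be as large as $t(f)^n$. If $K/L$ is not algebraic then $t(f)$ is at most the corresponding number for $K/L(y)$, for any transcendence basis $y$ of $K/L$ (see \ref{tlem}).\\

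\textbf{Theorem of} \cite{PSS}\textbf{.} (Pandey, Saxena, Sinhababu) Algebraic independence of $n$-variate polynomials with circuit size $s$ and inseparable degree at most $t$ can be tested in randomized time polynomial in $s$ and $\binom{n+t}{n}$.\\

Their test moves the origin to a random point and performs linear algebra on all monomials of degree at most $t$. It takes polynomial time for constant $t$, but superpolynomial time as soon as $t$ tends to infinity with $n$, and exponential time for $t=n$. To our knowledge this is the best previous bound in terms of $t$. We replace it by a polynomial.\\

\textbf{Main Theorem \ref{mainthm}.} (Paraphrased) Given a circuit of size $s$ for $f_1,\dots,f_m\in\mathbb{F}_q[x_1,\dots,x_n]$ and a bound $t\geq t(f)$, the following can be computed in randomized time polynomial in $s$, $t$ and $\log q$.
\begin{enumerate}
\item A transcendence basis of $L$ among the $f_l$.
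\item The number $t(f)$.
\item The inseparable degree $[K:L]_i$, if $K/L$ is algebraic.
\end{enumerate}
Randomness is used only to test polynomial identities.\\

No assumption is made on $p$, on $n$, or on the degrees of the $f_l$, which may be exponential in $s$. The theorem determines the complexity of the problem for polynomially bounded inseparability: it is polynomial-time equivalent to identity testing (see \ref{converse}). It does not settle the unrestricted problem, because $t(f)$ can be exponential in $s$ (see \ref{chainexa}).\\

The algorithm rests on an extension of Jacobi's formula. We construct matrices $M_0,M_1,M_2,\dots$, each with $m$ rows and at most $n$ columns, of which $M_0$ is the usual Jacobian matrix.\\

\textbf{Theorem \ref{rankthm}.} We have
$$\trdeg_k L=\sum_{j\geq 0}\rank M_j,$$
and $M_j=0$ whenever $p^j>t(f)$.\\

\textbf{Example \ref{monomialexa}.} Let $p$ be odd. The polynomials $x^{p-1}y$ and $xy^{p-1}$ are independent, although their Jacobian matrix has rank $1$. The matrix $M_1$ has the single nonzero entry $2x/y$, which supplies the missing rank.\\

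\textbf{Strategy of proof.} Choose a maximal set of the $f_l$ with independent differentials, and restrict the others to a formal fiber of this set through the generic point. The restrictions have zero differential, so they are power series in the $p$-th powers of the coordinates on the fiber. Taking these $p$-th powers as new variables gives a new system of power series, whose linear part is $M_1$. Repeating the step gives $M_2$, $M_3$ and so on.\\

These series have too many coefficients to be written down. Nor do we know small circuits for them, since the known way of taking the $p$-th root of a circuit has a cost exponential in the number of variables \cite{And}. We therefore only evaluate them along arcs, that is, at power series in one variable. Along an arc, the only $p$-th roots needed are those of scalars. An evaluation at level $j+1$ to precision $N$ then amounts to solving an implicit equation at level $j$ to precision $pN$.\\

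The recursion has depth $\log_p t$, so it is essential not to lose a factor of $n$ at each level. For this reason we solve the implicit equations without ever forming their Jacobian matrices along the arc. Each level then costs a factor $O(p^2)$, with an absolute constant.\\

Several ingredients come from earlier work. The chain of fields $L(x_1^{p^j},\dots,x_n^{p^j})$ and its numerical invariants belong to the classical theory of inseparable extensions \cite{Pic}, \cite{Kra}, \cite{Ras}. Frobenius twists are used to detect algebraic independence by tangent spaces in \cite{BDP}. Expanding to order about $t$ at a generic point is the idea of \cite{PSS}. Newton iteration and divide-and-conquer lifting are standard in computer algebra, see \cite{vdH} and \cite{BL}. Our contribution is the recursive evaluation of Section 4 and the resulting bound.\\

Section 2 collects the facts about fields and circuits that we use. Section 3 constructs the matrices $M_j$ and proves the recursion between the associated power series. Section 4 contains the algorithm, the proof of the main theorem, and examples.

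\begin{nota} The following are fixed from now on.
\begin{itemize}
\item[-] $k$ is the field with $q$ elements and $p$ is its characteristic.
\item[-] $K=k(x_1,\dots,x_n)$, and $\Lambda=\bigcup_h K^{1/p^h}$ is its perfect closure.
\item[-] $f_1,\dots,f_m\in k[x_1,\dots,x_n]$ and $L=k(f_1,\dots,f_m)$.
\item[-] $K_j=L(x_1^{p^j},\dots,x_n^{p^j})$. Thus $K_0=K$ and, as $k$ is perfect, $K_{j+1}=L\cdot K_j^p$.
\item[-] $R=\Lambda[[\tau]]$.
\item[-] For a vector $w$, we write $w^p$ for the vector of $p$-th powers of its entries.
\item[-] The constants implied by $O(\cdot)$ are absolute.
\end{itemize}
\end{nota}

\section{Background}

Nothing in this section is new. Proofs of the quoted facts about fields can be found in \cite[\S 26]{Mat} and \cite[Chapter 16]{Eis}.

\subsection{Differentials and separability}

A finitely generated field extension $E/F$ is \emph{separable} if it has a \emph{separating transcendence basis}, that is, a transcendence basis $b$ such that $E/F(b)$ is separable algebraic.

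\begin{thm}\label{fieldthm} Let $E/F$ be a finitely generated extension in characteristic $p$, and let $b_1,\dots,b_r\in E$ be such that $db_1,\dots,db_r$ is a basis of $\Omega_{E/F}$.
\begin{enumerate}
\item The monomials $b_1^{\alpha_1}\cdots b_r^{\alpha_r}$ with $0\leq\alpha_i<p$ form a basis of $E$ over $F\cdot E^p$.
\item We have $r\geq\trdeg_F E$, with equality if and only if $E/F$ is separable. In that case $b_1,\dots,b_r$ is a separating transcendence basis.
\item If $F$ is perfect then $E/F$ is separable. If $E/F$ is separable then so is $E'/F$ for every intermediate field $E'$.
\end{enumerate}
\end{thm}

\begin{lem}\label{tlem} Let $y$ be a transcendence basis of $K/L$. If every $x_i^{p^e}$ is separable over $L(y)$ then $t(f)\leq p^e$. In particular $t(f)$ exists and is at most $[K:L(y)]_i$. The extension $K_j/L$ is separable if and only if $p^j\geq t(f)$.
\end{lem}
\begin{proof}
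Let $E$ be the separable closure of $L(y)$ in $K$. Then $E/L$ is separable and $K_e\subset E$, so $K_e/L$ is separable by \ref{fieldthm}(3). The hypothesis holds for $p^e=[K:E]$ because $K/E$ is purely inseparable. The last statement follows from \ref{fieldthm}(3), as the fields $K_j$ decrease.
\end{proof}

\subsection{Taylor expansions}

Let $b=(b_1,\dots,b_n)$ be a separating transcendence basis of a finitely generated extension $E/k$. The derivations $\partial/\partial b_i$ of $k(b)$ extend uniquely to $E$, and $dg=\sum_i(\partial g/\partial b_i)\,db_i$ for $g\in E$.

\begin{lem}\label{taylorlem}\
\begin{enumerate}
\item There is a $k$-algebra map $T:E\rightarrow E[[z_1,\dots,z_n]]$ with $T(b_i)=b_i+z_i$ and
$$T(g)\equiv g+\sum_i\frac{\partial g}{\partial b_i}z_i \mod (z_1,\dots,z_n)^2\qquad\text{for all } g\in E.$$
\item Two $k$-algebra maps from $E$ to a complete local ring coincide if they agree on $b$ and agree modulo the maximal ideal.
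\end{enumerate}
\end{lem}
\begin{proof}
The substitution $b_i\mapsto b_i+z_i$ sends nonzero elements of $k[b]$ to units, so it is defined on $k(b)$. Write $E=k(b)(\alpha)$, where $\alpha$ is a simple root of its minimal polynomial. By Hensel's lemma the map extends to $E$ with $T(\alpha)\equiv\alpha$. The coefficient of $z_i$ in $T$ is a derivation that agrees with $\partial/\partial b_i$ on $b$, hence on $E$. Part 2 is the uniqueness statement in Hensel's lemma.
\end{proof}

\subsection{Circuits and identity testing}

An arithmetic circuit over $k$ builds polynomials from variables and constants by additions, subtractions and multiplications of two arguments. Its size $s$ counts all gates, including inputs and outputs, so $s\geq m,n$. \emph{Identity testing} is the problem of deciding whether a circuit computes the zero polynomial.

\begin{thm}\label{pitthm}\cite{Sch}, \cite{Zip} Identity testing over $k$ can be performed with error probability at most $2^{-h}$ in randomized time polynomial in $s$, $h$ and $\log q$.
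\end{thm}

Indeed the degree is at most $2^s$, so it suffices to evaluate at a random point over an extension of $k$ with at least $2^{s+h}$ elements.

\section{Higher Jacobian Matrices}

The matrix $M_j$ will be the Jacobian matrix of $f$ computed in the field $K_j$, with respect to suitable coordinates. The first subsection chooses the coordinates. The second describes how the Taylor expansion of $f$ changes in passing from $K_j$ to $K_{j+1}$.

\subsection{The matrices and their ranks}

\begin{dfc}\label{const} We construct disjoint sets $I_0,I_1,\dots\subset\{1,\dots,m\}$ and nested sets $\{1,\dots,n\}=J_0\supset J_1\supset\cdots$ with the following property. Writing $I_{<j}=I_0\cup\dots\cup I_{j-1}$, the family
$$B_j=(f_l)_{l\in I_{<j}}\ \cup\ (x_i^{p^j})_{i\in J_j}$$
is a separating transcendence basis of $K_j/k$.\\

This holds for $j=0$. If it holds for $j$, take partial derivatives in $K_j$ with respect to $B_j$ and define
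$$M_j=\left(\frac{\partial f_l}{\partial (x_i^{p^j})}\right)_{1\leq l\leq m,\ i\in J_j},\qquad n_j=\rank M_j.$$
Choose an invertible $n_j\times n_j$ submatrix $A_j$ of $M_j$. Let $I_j$ be its set of rows and $P_j$ its set of columns, and put $J_{j+1}=J_j\setminus P_j$. Empty matrices are allowed. The rows of $M_j$ indexed by $I_{<j}$ are zero, so $I_j$ is disjoint from $I_{<j}$. The next proposition completes the induction.
\end{dfc}

\begin{pro}\label{basispro} We have $\dim\Omega_{K_j/L}=|J_{j+1}|$, and $B_{j+1}$ is a separating transcendence basis of $K_{j+1}/k$.
\end{pro}
\begin{proof}
The space $\Omega_{K_j/L}$ is the quotient of $\Omega_{K_j/k}$ by the span of $df_1,\dots,df_m$. Using the basis of $\Omega_{K_j/k}$ given by $B_j$, we see that its dimension is $|J_j|-n_j=|J_{j+1}|$. By \ref{fieldthm}(1),
$$[K_j:K_{j+1}]=p^{|J_{j+1}|}.$$

Consider the family
$$B'=(f_l)_{l\in I_{<j+1}}\ \cup\ (x_i^{p^j})_{i\in J_{j+1}}.$$
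As $A_j$ is invertible, the differentials of $B'$ form a basis of $\Omega_{K_j/k}$. By \ref{fieldthm}(1), the field $E=K_j^p(f_l: l\in I_{<j+1})$ has index $p^{|J_{j+1}|}$ in $K_j$. Since $E\subset K_{j+1}$, we conclude that $E=K_{j+1}$.\\

By \ref{fieldthm}(2) and (3), $K_j$ is separable algebraic over $k(B')$. Applying Frobenius, $K_j^p$ is separable algebraic over $k(B'^p)$. Adjoining the $f_l$ with $l\in I_{<j+1}$ to both fields shows that $K_{j+1}$ is separable algebraic over $k(B_{j+1})$. Finally, $B_{j+1}$ has $n=\trdeg_kK_{j+1}$ elements, so it is a transcendence basis.
\end{proof}

\begin{thm}\label{rankthm}\
\begin{enumerate}
\item For every $j$, the polynomials $f_l$ with $l\in I_{<j}$ are algebraically independent.
\item $\trdeg_kL=\sum_{j\geq0}n_j$.
\item $t(f)\leq p^e$ if and only if $n_j=0$ for all $j>e$.
\item If $K/L$ is algebraic then $\log_p[K:L]_i=\sum_{j\geq 0}j\,n_j$.
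\end{enumerate}
\end{thm}
\begin{proof}
Part 1 holds because these polynomials belong to $B_j$.\\

Put $\delta=n-\trdeg_kL$, which equals $\trdeg_LK_j$ for every $j$. By \ref{basispro},
$$r_j:=\dim\Omega_{K_j/L}=n-(n_0+\dots+n_j).$$
By \ref{fieldthm}(2) and \ref{tlem}, we have $r_j=\delta$ if and only if $p^j\geq t(f)$. Taking $j$ large gives part 2. It follows that $r_e-\delta=\sum_{j>e}n_j$, which gives part 3.\\

Suppose $\delta=0$ and $p^e\geq t(f)$. Then $K_e/L$ is separable algebraic and $K/K_e$ is purely inseparable. Hence
$$\log_p[K:L]_i=\log_p[K:K_e]=\sum_{c<e}r_c=\sum_{c<e}\sum_{j>c}n_j=\sum_j j\,n_j.\qedhere$$
\end{proof}

\subsection{A recursion for the Taylor series}

\begin{df} Apply \ref{taylorlem} to $K_j$ and $B_j$, using a variable $v_l$ for $f_l$ $(l\in I_{<j})$ and a variable $u_i$ for $x_i^{p^j}$ $(i\in J_j)$. This gives a map $T_j:K_j\rightarrow K_j[[v,u]]$. Define $\Phi_j=(\Phi_{j,1},\dots,\Phi_{j,m})\in K_j[[u]]^m$ by
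$$\Phi_{j,l}(u)=T_j(f_l)|_{v=0}-f_l.$$
\end{df}

Directly from the definition,
\begin{equation}\label{linear}
\Phi_0(u)=f(x+u)-f(x)\qquad\text{and}\qquad\Phi_j(u)\equiv M_ju\mod (u)^2.
\end{equation}

Split the variables of $\Phi_j$ as $u=(y,w)$, where $y$ is indexed by $P_j$ and $w$ by $J_{j+1}$. Since $A_j$ is invertible, the formal implicit function theorem gives a unique vector $\psi_j(w)$ of power series over $K_j$, without constant terms, such that
$$\Phi_{j,l}(\psi_j(w),w)=0\qquad\text{for all } l\in I_j.$$

\begin{pro}\label{recpro} In $K_j[[w]]^m$ we have
$$\Phi_j(\psi_j(w),w)=\Phi_{j+1}(w^p).$$
\end{pro}
\begin{proof}
We compare two $k$-algebra maps $K_{j+1}\rightarrow K_j[[w]]$. The first is the restriction of $T_j$, followed by the substitution $v=0$, $u=(\psi_j(w),w)$. The second is $T_{j+1}$, followed by the substitution $v=0$, $u=w^p$. Both reduce to the inclusion $K_{j+1}\subset K_j$ modulo $(w)$.\\

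The first map fixes $f_l$ for $l\in I_{<j}$ because $v=0$, and for $l\in I_j$ by the definition of $\psi_j$. For $i\in J_{j+1}$ it sends $x_i^{p^{j+1}}$ to
$$(x_i^{p^j}+w_i)^p=x_i^{p^{j+1}}+w_i^p.$$
The second map takes the same values on $B_{j+1}$. By \ref{taylorlem}(2) the two maps are equal. Applying them to $f_1,\dots,f_m\in K_{j+1}$ gives the result.
\end{proof}

\section{Computing the Matrices}

We first describe the algorithm as a computation in $\Lambda$ that starts from $x_1,\dots,x_n$, the elements $0$ and $1$, and the constants of the circuit. An \emph{operation} is an addition, a subtraction, a multiplication, a division by a nonzero element, a $p$-th root, or a test for zero. The bookkeeping between operations adds only polynomial overhead. The third subsection explains how the operations are carried out.

\subsection{Solving an implicit equation from its values}

\begin{df} Let $G$ be a vector of elements of $R[[y_1,\dots,y_a]]$. For $y\in(\tau R)^a$ the value $G(y)$ is defined, and its class modulo $\tau^N$ depends only on $y$ modulo $\tau^N$. An \emph{evaluation procedure of cost $C$} for $G$ is a procedure which, for every power of two $N$ and every $y\in(\tau R)^a$, computes $G(y)\bmod\tau^N$ from $y\bmod\tau^N$ in at most $CN^2$ operations.
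\end{df}

The point of the next lemma is that its implied constant does not depend on $a$.

\begin{lem}\label{solvelem} Let $G\in R[[y_1,\dots,y_a]]^a$, with Jacobian matrix $G'$. Suppose that $G(0)\equiv0$ and $G'(0)\equiv A$ modulo $\tau$, where $A\in GL_a(\Lambda)$. Suppose we are given $A^{-1}$ and an evaluation procedure of cost $C\geq a^2$ for $G$. Then, for every power of two $N$, the unique zero $y^*\in(\tau R)^a$ of $G$ can be computed modulo $\tau^N$ in $O(CN^2)$ operations.
\end{lem}
\begin{proof}
The zero exists and is unique by Hensel's lemma. Below, $\ell$ is a power of two, and vectors known to finite precision are represented by polynomials in $\tau$. For $y\in(\tau R)^a$ and $v\in R^a$ we have $G'(y)\equiv A\bmod\tau$ and
\begin{equation}\label{diff}
G(y+\tau^\ell v)\equiv G(y)+\tau^\ell G'(y)v\mod\tau^{2\ell}.
\end{equation}

Step 1: Given $y$ and $v$, the vector $G'(y)v\bmod\tau^\ell$ can be computed in $O(C\ell^2)$ operations.\\

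By (\ref{diff}), this takes two evaluations of $G$ modulo $\tau^{2\ell}$ and a subtraction.\\

Step 2: Given $y$ and $b\in R^a$, the congruence $G'(y)v\equiv b\bmod\tau^\ell$ can be solved in $O(C\ell^2)$ operations.\\

For $\ell=1$ take $v=A^{-1}b(0)$. For $\ell>1$, first find a solution $v_0$ modulo $\tau^{\ell/2}$. Use step 1 to compute
$$b_1=\tau^{-\ell/2}\left(b-G'(y)v_0\right)\mod\tau^{\ell/2}.$$
Then solve $G'(y)v_1\equiv b_1\bmod\tau^{\ell/2}$ and return $v_0+\tau^{\ell/2}v_1$. The number $U(\ell)$ of operations satisfies
$$U(1)=O(C),\qquad U(\ell)\leq2U(\ell/2)+O(C\ell^2).$$
Hence $U(\ell)=O\left(C\sum_{i\geq0}2^i(\ell/2^i)^2\right)=O(C\ell^2)$.\\

Step 3: Given $y\equiv y^*\bmod\tau^\ell$, the vector $y^*\bmod\tau^{2\ell}$ can be computed in $O(C\ell^2)$ operations.\\

Write $y^*=y+\tau^\ell v$. By (\ref{diff}), $G(y)$ is divisible by $\tau^\ell$ and
$$G'(y)v\equiv-\tau^{-\ell}G(y)\mod\tau^\ell.$$
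One evaluation gives the right hand side. As $G'(y)$ is invertible, step 2 then gives $v\bmod\tau^\ell$.\\

Start from $y=0$ and apply step 3 for $\ell=1,2,4,\dots,N/2$. The total is $O(CN^2)$ operations.
\end{proof}

\subsection{Evaluation along arcs}

\begin{pro}\label{evalpro} There is an absolute constant $\kappa\geq1$ with the following property. Suppose that $f$ is given by a circuit of size $s$, and that $I_c$, $P_c$ and $A_c^{-1}$ are known for all $c<j$. Then $\Phi_j$ has an evaluation procedure of cost
$$C_j=2s^2(\kappa p^2)^j.$$
\end{pro}
\begin{proof}
For $j=0$, run the circuit in $\Lambda[\tau]/(\tau^N)$ on the input $x+u$ and discard the constant terms. Each gate takes at most $2N^2$ operations, so the claim follows from (\ref{linear}).\\

Assume the claim for $j$. Let $u$ be a vector indexed by $J_{j+1}$, whose entries are polynomials in $\tau$ of degree less than $N$ without constant term. Let $N'$ be the power of two with $pN\leq N'<2pN$. We compute $\Phi_{j+1}(u)\bmod\tau^N$ as follows.
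\begin{enumerate}
\item Replace each coefficient of $u$ by its $p$-th root, and call the result $w$. Then $w(\tau)^p=u(\tau^p)$. This takes at most $nN$ operations.
\item Let $G(y)=(\Phi_{j,l}(y,w))_{l\in I_j}$, with $y$ indexed by $P_j$. By (\ref{linear}), $G$ satisfies the hypotheses of \ref{solvelem} with $A=A_j$. The procedure for $\Phi_j$ is an evaluation procedure for $G$ of cost $C_j\geq n^2$. The zero of $G$ is $\psi_j(w)$. Compute it modulo $\tau^{N'}$ in $O(C_jN'^2)$ operations. This step is omitted if $n_j=0$.
\item Compute $\Phi_j(\psi_j(w),w)\bmod\tau^{N'}$ in $C_jN'^2$ operations.
\end{enumerate}
Write $\Phi_{j+1}(u(\tau))=\sum_ic_i\tau^i$ with $c_i\in\Lambda^m$. By \ref{recpro},
$$\Phi_j(\psi_j(w),w)=\Phi_{j+1}(u(\tau^p))=\sum_ic_i\tau^{pi}.$$
As $N'\geq pN$, the vectors $c_0,\dots,c_{N-1}$ can be read off from the result of the third step. The total number of operations is $O(p^2C_jN^2)$, with an implied constant that does not involve $\kappa$. We take $\kappa$ to be at least this constant.
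\end{proof}

\begin{thm}\label{countthm} For every $e\geq0$, the matrices $M_0,\dots,M_e$ and the sets $I_0,\dots,I_e$ can be computed in $O(s^3(\kappa p^2)^e)$ operations.
\end{thm}
\begin{proof}
Suppose that the levels $c<j$ have been computed. Let $\varepsilon_i$ be the standard basis vector indexed by $i\in J_j$. By (\ref{linear}), the column of $M_j$ indexed by $i$ is the coefficient of $\tau$ in $\Phi_j(\tau\varepsilon_i)$. By \ref{evalpro} with $N=2$, all the columns are found in $4nC_j$ operations. Gaussian elimination then gives $I_j$, $P_j$ and $A_j^{-1}$ in $O(s^3)$ operations. Sum over $j\leq e$.
\end{proof}

\subsection{Reduction to identity testing}

It remains to perform the operations of $\Lambda$. Taking a $p$-th root by duplicating a circuit could double its size each time. We avoid this by computing all the roots that may be needed side by side.

\begin{lem}\label{simlem} A computation in $\Lambda$ that uses at most $S$ starting values and operations, with $S$ known in advance, can be simulated deterministically in time polynomial in $S$ and $\log q$, given an oracle for identity testing over $k$.
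\end{lem}
\begin{proof}
Put $z_i=x_i^{1/p^S}$. These elements are algebraically independent over $k$. We build a single circuit in the variables $z_i$ and maintain the following invariant. If $g$ is produced at step $\ell$, where starting values count as step $0$, then for each $0\leq h\leq S-\ell$ we know two gates that compute a numerator and a nonzero denominator of $g^{1/p^h}$.\\

For the starting values, the elements $x_i^{1/p^h}=z_i^{p^{S-h}}$ are obtained by repeated squaring and multiplication. Roots of constants lie in $k$ and are computed directly.\\

Suppose that step $\ell$ is an arithmetic operation. The map $g\mapsto g^{1/p^h}$ is a field automorphism of $\Lambda$, so for each $h$ we perform the same operation on the corresponding fractions. This adds $O(S)$ gates.\\

Suppose that step $\ell$ takes the $p$-th root of a value $g$ from step $\ell'<\ell$. We need $g^{1/p^{h+1}}$ for $h\leq S-\ell$. These are already available, because $h+1\leq S-\ell'$.\\

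Finally, a test for zero is an identity test on a numerator.
\end{proof}

\begin{thm}\label{mainthm} There is a deterministic algorithm, with an oracle for identity testing, that has the following behavior. Its input is a circuit of size $s$ for $f_1,\dots,f_m\in\mathbb{F}_q[x_1,\dots,x_n]$ and an integer $t\geq1$. In time polynomial in $s$, $t$ and $\log q$, it returns a set $I$ such that $(f_l)_{l\in I}$ is algebraically independent. If $t\geq t(f)$ then
\begin{enumerate}
\item $(f_l)_{l\in I}$ is a transcendence basis of $L/k$,
\item the algorithm also returns $t(f)$, and
\item if $|I|=n$, it also returns $[K:L]_i$.
\end{enumerate}
The same is achieved without the oracle, with probability at least $2/3$, by a randomized algorithm that runs in time polynomial in $s$, $t$ and $\log q$.
\end{thm}
\begin{proof}
Let $e=\lfloor\log_pt\rfloor$. Since $2^e\leq p^e\leq t$, we have
$$(\kappa p^2)^e\leq t^{2+\log_2\kappa}.$$
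So the computation of \ref{countthm} uses $S=O(s^3t^{2+\log_2\kappa})$ operations. Simulate it by \ref{simlem} and return $I=I_0\cup\dots\cup I_e$. This family is independent by \ref{rankthm}(1).\\

If $t\geq t(f)$ then $p^e\geq t(f)$, so $n_j=0$ for $j>e$ by \ref{rankthm}(3). Thus all the numbers $n_j=|I_j|$ are known. The three assertions now follow from parts 2, 3 and 4 of \ref{rankthm}.\\

For the last statement, answer each of the at most $S$ oracle queries by \ref{pitthm}, with error probability at most $1/(3S)$.
\end{proof}

\begin{rem}\label{converse} The oracle cannot be removed without derandomizing identity testing. Given a circuit for $g(x_1,\dots,x_{n-1})$, let $f_1=x_ng$. If $g=0$ then $L=k$, and otherwise $K=L(x_1,\dots,x_{n-1})$. In both cases $K/L$ is purely transcendental, so $t(f)=1$. Moreover $f_1$ is transcendental over $k$ if and only if $g\neq0$. Hence testing algebraic independence, with a bound on $t(f)$ given in unary, is equivalent to identity testing under deterministic polynomial-time Turing reductions.
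\end{rem}

\begin{rem} No bound on $t(f)$ is needed to recognize an independent family. Run the algorithm for $t=1,p,p^2,\dots$ until $|I|=m$. If the $f_l$ are independent, this happens after time polynomial in $s$, $t(f)$ and $\log q$.
\end{rem}

\subsection{Examples}

\begin{exa}\label{monomialexa}(Two monomials) Let $f_1=x^{p-1}y$ and $f_2=xy^{p-1}$. Then
$$M_0=\begin{pmatrix}-x^{p-2}y&x^{p-1}\\ y^{p-1}&-xy^{p-2}\end{pmatrix}$$
has rank $1$. Take $A_0$ to be its upper left entry. Keeping $f_1$ constant gives
$$x+\psi_0(w)=x(1+w/y)^{-1/(p-1)}.$$
Along this fiber, $f_2$ is multiplied by
$$(1+w/y)^{p-1-\frac{1}{p-1}}=(1+w^p/y^p)^{\frac{p-2}{p-1}},$$
which is a series in $w^p$, in agreement with \ref{recpro}. Therefore
$$\Phi_{1,2}(u)=f_2\cdot\left((1+u/y^p)^{\frac{p-2}{p-1}}-1\right),\qquad M_1=\begin{pmatrix}0\\2x/y\end{pmatrix}.$$
For odd $p$ we get $n_0=n_1=1$, so the pair is independent and $t(f)=[K:L]_i=p$. For $p=2$ we get $M_1=0$, and indeed $f_1=f_2$.
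\end{exa}

\begin{exa}(Small inseparability and large inseparable degree) Let $n\geq4$ be even and let $p$ be a prime with $n\leq p\leq2n$. Take $n/2$ copies of the previous pair in disjoint variables, and compose with any automorphism of affine space that has a circuit of polynomial size. Then $t(f)=p\leq2n$, while $[K:L]_i=p^{n/2}$ and $\binom{n+p}{n}\geq2^n$. The bound of \cite{PSS} is exponential on these inputs, and that of \ref{mainthm} is polynomial.
\end{exa}

\begin{exa}\label{chainexa}(Exponential inseparability) Let $p=2$, let $f_i=x_{i+1}+x_i^2$ for $i<n$, and let $f_n=x_n$. Then $K=k(x_1,f_1,\dots,f_{n-1})$, and $f_n$ is the sum of $x_1^{2^{n-1}}$ and a polynomial in $f_1,\dots,f_{n-1}$. Hence
$$L=k(x_1^{2^{n-1}},f_1,\dots,f_{n-1})\qquad\text{and}\qquad t(f)=2^{n-1}.$$
So $t(f)$ can be exponential even for quadratic polynomials. A polynomial-time test for all inputs would follow if the dependence on $t$ in \ref{mainthm} could be made polynomial in $\log t$. We do not know how to do this.
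\end{exa}

\begin{thebibliography}{DGW}

\bibitem[And]{And} R. Andrews, \emph{Algebraic hardness versus randomness in low characteristic}, 35th Computational Complexity Conference (2020).

\bibitem[BDP]{BDP} G. P. Bollen, J. Draisma and R. Pendavingh, \emph{Algebraic matroids and Frobenius flocks}, Adv. Math. 323 (2018).

\bibitem[BL]{BL} J. Berthomieu and R. Lebreton, \emph{Relaxed $p$-adic Hensel lifting for algebraic systems}, ISSAC (2012).

\bibitem[BMS]{BMS} M. Beecken, J. Mittmann and N. Saxena, \emph{Algebraic independence and blackbox identity testing}, Inform. and Comput. 222 (2013).

\bibitem[DGW]{DGW} Z. Dvir, A. Gabizon and A. Wigderson, \emph{Extractors and rank extractors for polynomial sources}, Comput. Complexity 18 (2009).

\bibitem[Eis]{Eis} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Springer, 1995.

\bibitem[GSS]{GSS} Z. Guo, N. Saxena and A. Sinhababu, \emph{Algebraic dependencies and PSPACE algorithms in approximative complexity over any field}, Theory Comput. 15 (2019).

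\bibitem[Kay]{Kay} N. Kayal, \emph{The complexity of the annihilating polynomial}, 24th IEEE Conference on Computational Complexity (2009).

\bibitem[Kra]{Kra} H. Kraft, \emph{Inseparable K\"orpererweiterungen}, Comment. Math. Helv. 45 (1970).

\bibitem[Mat]{Mat} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge University Press, 1986.

\bibitem[MSS]{MSS} J. Mittmann, N. Saxena and P. Scheiblechner, \emph{Algebraic independence in positive characteristic: a $p$-adic calculus}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem[Pic]{Pic} G. Pickert, \emph{Inseparable K\"orpererweiterungen}, Math. Z. 52 (1949).

\bibitem[PSS]{PSS} A. Pandey, N. Saxena and A. Sinhababu, \emph{Algebraic independence over positive characteristic: new criterion and applications to locally low-algebraic-rank circuits}, Comput. Complexity 27 (2018).

\bibitem[Ras]{Ras} R. Rasala, \emph{Inseparable splitting theory}, Trans. Amer. Math. Soc. 162 (1971).

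\bibitem[Sch]{Sch} J. T. Schwartz, \emph{Fast probabilistic algorithms for verification of polynomial identities}, J. ACM 27 (1980).

\bibitem[vdH]{vdH} J. van der Hoeven, \emph{Relax, but don't be too lazy}, J. Symbolic Comput. 34 (2002).

\bibitem[Zip]{Zip} R. Zippel, \emph{Probabilistic algorithms for sparse polynomials}, EUROSAM (1979).

\end{thebibliography}

\end{document}
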